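\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[Hecke translates and simple zeros]{Algebraic independence of Hecke translates and the simple zeros of holomorphic Hecke cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hecke cusp form of weight $k$ has about $k/12$ zeros on the modular surface, counted with multiplicity. We prove that for every $\epsilon>0$, all but $O_\epsilon(1)$ Hecke cusp forms of each weight $k$ have more than $(1-\epsilon)k/12$ simple zeros. The same bound holds for every form whose coefficient field has sufficiently large degree. Earlier methods for isolating zeros work high in the cusp, in a region containing fewer than $k^{1/2}$ of them.

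We show that a form with many multiple zeros satisfies a polynomial relation of bounded degree between its Hecke translates and their derivatives, and that only boundedly many forms of each weight satisfy such a relation.
\end{abstract}
\maketitle

\section{Introduction}

Put $\Gamma=SL_2(\Z)$ and $\mathbb{X}=\Gamma\backslash\mathbb{H}$. For an even integer $k\geq 12$, let $H_k$ be the set of normalized Hecke eigenforms in the space of holomorphic cusp forms of weight $k$ for $\Gamma$, so that $|H_k|=k/12+O(1)$. We write $f\in H_k$ as
\[
f(z)=\sum_{n\geq1}a_f(n)q^n,\qquad q=e^{2\pi iz},\qquad a_f(n)=\lambda_f(n)n^{\frac{k-1}{2}},\qquad a_f(1)=1.
\]
The coefficients are multiplicative and generate a number field $\Q(f)$. By the valence formula,
\begin{equation}\label{valence}
\sum_{z\in\mathbb{X}}\frac{\ord_zf}{\nu_z}=\frac{k}{12}-1,
\end{equation}
where $\ord_z f$ is the order of vanishing on $\mathbb{H}$ and $\nu_z\in\{1,2,3\}$ is the order of the stabilizer of $z$ in $\Gamma/\{\pm1\}$.

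\subsection{Number of simple zeros of Hecke cusp forms}
Let $S(f)$ be the number of $z\in\mathbb{X}$ with $\ord_zf=1$. For the Eisenstein series, the argument of Rankin and Swinnerton-Dyer \cite{RS} shows that every non-elliptic zero is simple. It is natural to expect the same of $f\in H_k$, which would give $S(f)=k/12+O(1)$.

The zeros of $f$ equidistribute in $\mathbb{X}$ as $k\to\infty$, by the work of Rudnick \cite{Ru} and of Holowinsky and Soundararajan \cite{HS}. This says nothing about $S(f)$, since the zeros of $f^2$ equidistribute as well. Individual zeros have been located only high in the cusp, where $f$ can be approximated by one Fourier term at suitable heights.

\begin{theorem}[\cite{GS,LMR}]\label{known}
If $\sqrt{k\log k}\ll Y<k/100$, every $f\in H_k$ has $\asymp k/Y$ zeros with $\mathrm{Im}\,z\geq Y$. Given $\epsilon>0$, if $k$ and $k/Y$ are large enough, then for more than $(1-\epsilon)|H_k|$ forms a proportion $\gg_\epsilon1$ of these zeros lie on the imaginary axis.
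\end{theorem}

The zeros on the axis are found as sign changes, so they have odd order. However, the whole region in Theorem \ref{known} contains only $O(\sqrt{k/\log k})$ zeros, and we know of no earlier result giving even $S(f)\geq k^{1/2}$ for infinitely many $f$. We obtain the expected main term.

\begin{theorem}\label{main}
Let $\epsilon>0$. The number of $f\in H_k$ that do not satisfy
\begin{equation}\label{goal}
S(f)>(1-\epsilon)\frac{k}{12}
\end{equation}
is bounded by a constant depending only on $\epsilon$.
\end{theorem}

In particular, if $\omega(k)\to\infty$ arbitrarily slowly, then $S(f)\sim k/12$ after at most $\omega(k)$ forms are removed from each $H_k$.

\begin{remark}
Our proof does not make the constant effective. We do not prove that the exceptional set is empty for large $k$, nor that every non-elliptic zero is simple.
\end{remark}

\subsection{Algebraic independence of Hecke translates}
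Let $M$ be a squarefree positive integer, and put
\[
N=\prod_{p|M}(p+1),\qquad Q=\prod_{p|M}(p+2).
\]
Let $\vartheta=q\frac{d}{dq}-\frac{k}{12}E_2$ be the Serre derivative in weight $k$, where $E_2=1-24\sum\sigma_1(n)q^n$. Consider the two groups of $N$ functions
\begin{equation}\label{translates}
f\Big(\frac{z+b}{d}\Big)\quad\text{and}\quad \vartheta\Big(f\Big(\frac{z+b}{d}\Big)\Big)\qquad (d|M,\ 0\leq b<d).
\end{equation}
A \emph{relation of level $M$} for $f$ is a nonzero complex polynomial in $2N$ variables, homogeneous in each group separately, that vanishes identically on the functions \eqref{translates}. Multiple zeros produce relations whose degree does not depend on $k$.

\begin{theorem}\label{multiple}
Let $M>1$ be squarefree and prime to $6$. If $f\in H_k$ has no relation of level $M$ and degree at most $8\sqrt{NQ}$, then
\[
S(f)\geq\frac{k}{12}-1-4k\prod_{p|M}\Big(\frac{p+1}{p+2}\Big)^{1/2}.
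\]
\end{theorem}

The product can be made arbitrarily small, because $\sum1/p$ diverges. For $M>1$ every form has relations of large degree, since the functions \eqref{translates} are modular forms on a fixed curve. Relations of bounded degree are rare.

\begin{theorem}\label{indep}
Fix a squarefree $M$ and $D\geq1$. The number of $f\in H_k$ having a relation of level $M$ and degree at most $D$ is $O_{M,D}(1)$, uniformly in $k$.
\end{theorem}

\begin{remark}
The polynomial behind Theorem \ref{multiple} plays the role of a symmetric differential in Bogomolov's method \cite{Bog}. For hyperplane arrangements in $\mathbb{P}^n$ with multiplicity $m\geq3$, such differentials were obtained by Darondeau and Rousseau \cite[Theorem C]{DR}, given at least $2n(\frac{2n}{m-2}+1)$ hyperplanes. We have to treat multiplicity two, with $Q$ hyperplanes in $\mathbb{P}^{N-1}$ and $Q/N$ growing very slowly.
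\end{remark}

\subsection{Individual forms}
The next two statements give conditions under which a given form is not exceptional.

\begin{corollary}\label{degree}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that \eqref{goal} holds whenever $[\Q(f):\Q]>C_\epsilon$.
\end{corollary}

Maeda's conjecture \cite{HM} predicts that $[\Q(f):\Q]=|H_k|$. The much weaker assertion that this degree tends to infinity with $k$ would already give $S(f)\sim k/12$ for all Hecke cusp forms.

\begin{corollary}\label{size}
Let $\epsilon>0$. For every sufficiently large $T$ there is $c>0$ such that the following holds for all large $k$. If $f\in H_k$ and $|\lambda_f(p)|\geq e^{-ck}$ for at least $\epsilon\pi(T)$ primes $p\leq T$, then $f$ satisfies \eqref{goal}.
\end{corollary}

\section{Outline of the proof and preliminary results}

The form $f$ has $Q$ translates by integer matrices of determinant dividing $M$, but the Hecke relations confine them to a space of dimension at most $N$. A multiple zero of one translate is a point where the vector \eqref{translates} meets a certain subspace of codimension two in $\C^{2N}$. All $Q$ of these subspaces lie on a hypersurface of degree $O(\sqrt{NQ})$. Substituting \eqref{translates} into its equation gives a modular form of weight $O(k\sqrt{NQ})$ that vanishes at the multiple zeros of every translate. If this form is nonzero, counting its zeros proves Theorem \ref{multiple} (\S\ref{application}).

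To prove Theorem \ref{indep}, we place all Hecke cusp forms in one $3$-adic parameter space. The forms with a relation then fall into finitely many irreducible families. In \S\ref{first} we show that the Fourier coefficients with $n\leq T$, viewed as functions on such a family, have transcendence degree $O(T/\log^2T)$. In \S\ref{second} we show that this degree is $\gg T/\log T$ on any family with two or more parameters. The remaining families contain boundedly many forms of each weight.

\subsection{Hecke translates}\label{hecke}
For an integer matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of positive determinant, put
\[
(f|\gamma)(z)=(\det\gamma)^{k-1}(cz+d)^{-k}f(\gamma z).
\]
This depends only on the lattice $L=\Z^2\gamma$, and we denote it by $f_L$. Let $\mathcal{B}$ be the set of sublattices of $\Z^2$ of index dividing $M$. Let $\mathcal{B}_p$ consist of $\Z^2$ and its $p+1$ sublattices of index $p$. Writing $L=\bigcap_{p|M}L_p$ identifies $\mathcal{B}$ with $\prod_{p|M}\mathcal{B}_p$, so $|\mathcal{B}|=Q$.

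Given a $\Q(\zeta_M)$-algebra and elements $a_p$ in it, let $V_p$ be the module with generators $X_L$ ($L\in\mathcal{B}_p$) and the single relation
\[
\sum_{[\Z^2:L]=p}X_L=a_pX_{\Z^2}.
\]
Put $V=\bigotimes_{p|M}V_p$ and $X_L=\bigotimes X_{L_p}$ for $L\in\mathcal{B}$. The module $V$ is free of rank $N$. More precisely, for any choice of sublattices $L_p^0$ of index $p$,
\begin{equation}\label{basis}
\{X_L~:~L_p\neq L_p^0\text{ for all }p|M\}\quad\text{is a basis of }V.
\end{equation}
Let $V'$ be a second copy of $V$, with generators $Y_L$, and let $\mathcal{S}=\mathrm{Sym}(V\oplus V')$. This is a bigraded polynomial ring in $2N$ variables, on which $g\in\Gamma$ acts by $L\mapsto Lg$.

Work now over $\C$ with $a_p=a_f(p)$. Applying $|\gamma$, with $\det\gamma$ dividing $M/p$, to the identity $T_pf=a_f(p)f$ shows that the $f_L$ satisfy the defining relations of $V$. Hence $X_L\mapsto f_L$, $Y_L\mapsto\vartheta f_L$ defines a ring homomorphism $P\mapsto P(f)$ on $\mathcal{S}$. If $P$ has bidegree $(i,j)$, then $P(f)$ is a holomorphic modular form of weight $ik+j(k+2)$ for $\Gamma(M)$, and
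\begin{equation}\label{equiv}
(Pg)(f)=P(f)|g\qquad(g\in\Gamma).
\end{equation}

For $L_p^0=p\Z\oplus\Z$, the lattices in \eqref{basis} are $L(d,b)=\Z^2\left(\begin{smallmatrix}1&b\\0&d\end{smallmatrix}\right)$, and $f_{L(d,b)}(z)=d^{-1}f((z+b)/d)$. So a relation of level $M$ amounts to a nonzero bihomogeneous $P\in\mathcal{S}$ with $P(f)=0$. Over any base ring as above, we also have the basis
\[
X_{d,r}=\sum_{b\bmod d}e^{-2\pi ibr/d}X_{L(d,b)}\qquad(d|M,\ r\bmod d)
\]
of $V$, and the corresponding basis $Y_{d,r}$ of $V'$. It satisfies
\begin{equation}\label{classes}
X_{d,r}(f)=\sum_{n\equiv r\ (d)}a_f(n)q^{n/d}.
\end{equation}
Let $V_{\leq d}$ and $V_{<d}$ be the spans of the $X_{d',r}$ with $d'\leq d$ and $d'<d$, respectively.

\begin{lemma}\label{steinberg}
Over a field containing $\Q(\zeta_M)$, the spaces $V_{\leq d}$ and $V_{<d}$ are $\Gamma$-stable for every $d|M$, and $V_{\leq d}/V_{<d}$ is irreducible.
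\end{lemma}
\begin{proof}
Each $X_L$ is a combination of the $X_{L(d',b)}$ with $d'$ dividing the index of $L$. So the two spaces are spanned by all $X_L$ of index $\leq d$ and $<d$, and they are stable. The quotient is $\bigotimes_{p|d}V_p/\langle X_{\Z^2}\rangle$. Its factor at $p$ is the permutation representation of $SL_2(\F_p)$ on $\mathbb{P}^1(\F_p)$ modulo constants, which is absolutely irreducible by double transitivity. Finally, $\Gamma$ maps onto $\prod_{p|d}SL_2(\F_p)$.
\end{proof}

\subsection{Hypersurfaces through subspaces of codimension two}

\begin{lemma}\label{hyper}
Let $J_1,\ldots,J_m$ be ideals in a complex polynomial ring in $n$ variables, each generated by two independent linear forms. Then $\bigcap J_i$ contains a nonzero homogeneous polynomial of degree at most $5\sqrt{mn}$.
\end{lemma}
\begin{proof}
If $m\leq n$, take a product of $m$ linear forms. Otherwise put $\lambda=\frac12\sqrt{n/m}<\frac12$ and $s=1-\lambda$. For a graded space $I$, let $\Hilb_I=\sum_j(\dim I_j)s^j$.

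Let $I$ be a homogeneous ideal and let $J=(x,y)$ be one of the $J_i$. The image $I'$ of $I$ modulo $x$ is a quotient of $I/xI$. Multiplication by $x$ is injective, so $\Hilb_{I'}\leq(1-s)\Hilb_I$. Now $I'$ is an ideal in a polynomial ring in which $y\neq0$, and its image modulo $y$ is $I/(I\cap J)$. Repeating the argument gives $\Hilb_{I/(I\cap J)}\leq\lambda^2\Hilb_I$, that is,
\[
\Hilb_{I\cap J}\geq(1-\lambda^2)\Hilb_I.
\]
Starting from the whole ring, we find that $I=\bigcap J_i$ satisfies
\[
\Hilb_I\geq(1-\lambda^2)^m\lambda^{-n}\geq e^{-4m\lambda^2/3}\lambda^{-n}.
\]
Let $D$ be the least degree of a nonzero element of $I$. Since $s\leq(1-\lambda/2)^2$,
\[
\Hilb_I\leq\Big(1-\frac\lambda2\Big)^D\sum_{j\geq0}\binom{j+n-1}{j}\Big(1-\frac\lambda2\Big)^j\leq e^{-\lambda D/2}\Big(\frac2\lambda\Big)^n.
\]
Therefore $D\leq2n\lambda^{-1}\log2+\frac83m\lambda=(4\log2+\frac43)\sqrt{mn}$.
\end{proof}

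\begin{remark}
Adding up the conditions imposed by the $J_i$ gives degree $O(n\sqrt m)$. A bound of the same order for the regularity of a generic arrangement is proved in \cite{HHT}. We need the saving of $\sqrt n$, which makes the degree $o(m)$ as soon as $m/n\to\infty$.
\end{remark}

\subsection{A \texorpdfstring{$3$}{3}-adic parameter space}
Fix a field isomorphism $\C\cong\overline{\Q}_3$. Let $R=\Z_3[[x_1,x_2,y]]$ and $u_i=1+x_i$. The following construction is an instance of Boston's explicit method \cite{Bos}.

\begin{lemma}\label{param}
There are elements $A_\ell,B_\ell\in R$ for the primes $\ell\neq3$, and an element $\eta\in1+3\Z_3$ of infinite order, with the following properties.
\begin{enumerate}
\item For every $k$ and $f\in H_k$ there is a continuous $\Z_3$-algebra homomorphism $\varphi_f:R\to\overline{\Q}_3$ with
\[
\varphi_f(A_\ell)=a_f(\ell),\qquad\varphi_f(B_\ell)=\ell^{k-1},\qquad\varphi_f(u_1u_2)=\eta^{k-1}.
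\]
\item For $\ell\equiv1\pmod3$ we have $A_\ell\equiv u_1^{e_\ell}+u_2^{e_\ell}\pmod y$, where the exponents $e_\ell\in\Z_3$ are linearly independent over $\Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho_f$ be the $3$-adic Galois representation of $f$ \cite{De}. It is unramified outside $3$, has trace $a_f(\ell)$ at $\mathrm{Frob}_\ell$, and has determinant $\chi^{k-1}$, where $\chi$ is the cyclotomic character. It is absolutely irreducible \cite{Ri}. In level one, $a_f(\ell)\equiv1+\ell$ modulo every prime above $3$ for all $\ell\neq3$ (see \cite{Ha} and \cite[p.~710]{Se}). Thus the reduction of $\rho_f$ has semisimplification $1\oplus\overline\chi$. It follows that $\rho_f$ factors through $\Pi\rtimes\langle c\rangle$, where $c$ is complex conjugation and $\Pi$ is the Galois group of the maximal pro-$3$ extension of $\Q(\zeta_3)$ unramified outside $3$.

Since $\Q(\zeta_3)$ has class number one, Kummer theory identifies the Frattini quotient of $\Pi$ with the Galois group of $\Q(\zeta_9,3^{1/3})$ over $\Q(\zeta_3)$. This is $\F_3^2$, and $c$ acts on it with eigenvalues $1$ and $-1$. As $c$ has order prime to $3$, the eigenvectors lift to topological generators $s,t$ of $\Pi$ with $csc=s$ and $ctc=t^{-1}$ \cite[\S2]{Bos}.

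Choose a basis in which $\rho_f(c)=\mathrm{diag}(1,-1)$. Then $\rho_f(s)$ is diagonal. The eigenvalues of $\rho_f(s)$ and $\rho_f(t)$ are congruent to $1$ modulo the maximal ideal. The relation $ctc=t^{-1}$ therefore shows that $\rho_f(t)$ has determinant $1$ and equal diagonal entries. Its upper right entry is nonzero by irreducibility, and we scale the basis to make it $1$. So $\rho_f(s),\rho_f(t),\rho_f(c)$ are obtained from
\[
\mathsf{s}=\begin{pmatrix}u_1&0\\0&u_2\end{pmatrix},\qquad
\mathsf{t}=\begin{pmatrix}1+y&1\\2y+y^2&1+y\end{pmatrix},\qquad
\mathsf{c}=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
by evaluating $x_1,x_2,y$ at points of the open unit disc. Call this evaluation $\varphi_f$.

For each $\ell$, write a Frobenius element as $w_\ell(s,t)c^{j}$ with $j\in\{0,1\}$ and $w_\ell$ in the free pro-$3$ group on two letters. The matrices $\mathsf{s},\mathsf{t}$ lie in the pro-$3$ subgroup of $GL_2(R)$ of matrices that are upper unipotent modulo the maximal ideal. Let $A_\ell,B_\ell$ be the trace and determinant of $w_\ell(\mathsf{s},\mathsf{t})\mathsf{c}^j$, and let $\eta=\chi(s)$. This gives (1).

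If $\ell\equiv1\pmod3$, then $j=0$. Modulo $y$ the matrix $w_\ell(\mathsf{s},\mathsf{t})$ is triangular with diagonal entries $u_i^{e_\ell}$, where $e_\ell$ is the exponent sum of the first letter in $w_\ell$. Since $\chi(t)=1$, we have $\ell=\eta^{e_\ell}$. Hence $\eta$ has infinite order, and (2) follows from unique factorization.
\end{proof}

To include the Euler factor at $3$ and the weight, let
\[
\mathcal{R}=R\otimes_\Z\Q(\zeta_M)[A_3,B_3,\kappa],
\]
where $A_3,B_3,\kappa$ are indeterminates. This ring is Noetherian. Define $A(n)\in\mathcal{R}$ by the formal identity
\[
\sum_{n\geq1}A(n)n^{-s}=\prod_\ell(1-A_\ell\ell^{-s}+B_\ell\ell^{-2s})^{-1}.
\]
Extend $\varphi_f$ to $\mathcal{R}$ by sending $A_3,B_3,\kappa$ to $a_f(3),3^{k-1},k$. Then $\varphi_f(A(n))=a_f(n)$ for all $n$.

\section{Algebraic independence-I}\label{first}

\subsection{Reduction to irreducible families}\label{families}
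Fix $M$ and $D$. For each bidegree $(i,j)$ with $i+j\leq D$, consider the forms $f$, of all weights, with a relation of that bidegree. The closure of the points $\ker\varphi_f$ in $\mathrm{Spec}\,\mathcal{R}$ has finitely many irreducible components, and the points lying on a component are dense in it. Hence the forms with a relation of degree at most $D$ make up a finite union of sets $\mathcal{F}$ such that
\[
\mathfrak{P}=\bigcap_{f\in\mathcal{F}}\ker\varphi_f
\]
is prime, and all $f\in\mathcal{F}$ have a relation of one common bidegree. We call these sets \emph{families}. Fix a family and let $K=\Frac(\mathcal{R}/\mathfrak{P})$. We keep the names $A(n)$ and $\kappa$ for their images in $K$.

\begin{proposition}\label{upper}
In the field $K$ we have, for $T\geq2$,
\[
\td_\Q\Q(A(n):n\leq T)\ll_{\mathcal{F}}\frac{T}{\log^2T}.
\]
\end{proposition}

Form the ring $\mathcal{S}$ of \S\ref{hecke} over $K$, with $a_p=A(p)$. In $K[[q^{1/M}]]$ put
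\[
F_{d,r}=\sum_{n\equiv r\ (d)}A(n)q^{n/d},\qquad\vartheta=q\frac{d}{dq}-\frac{\kappa}{12}E_2.
\]
Let $P(F)$ be the result of substituting $F_{d,r}$ for $X_{d,r}$ and $\vartheta F_{d,r}$ for $Y_{d,r}$ in $P\in\mathcal{S}$.

\begin{lemma}\label{generic}
There is a nonzero bihomogeneous $P\in\mathcal{S}$ with $P(F)=0$. In each bidegree, the space of $P$ with $P(F)=0$ is $\Gamma$-stable.
\end{lemma}
\begin{proof}
Take the monomials of the common bidegree of the family, and evaluate them at $F$. Their coefficients form a matrix over $\mathcal{R}/\mathfrak{P}$ with one column for each monomial. By \eqref{classes}, every maximal minor is killed by $\varphi_f$ for every $f\in\mathcal{F}$. So these minors are zero, and the columns are dependent over $K$.

Suppose that $P$ is bihomogeneous and $P(F)=0$. We may assume that its coefficients lie in $\mathcal{R}/\mathfrak{P}$. Then $(\varphi_fP)(f)=0$ for $f\in\mathcal{F}$, and \eqref{equiv} gives $(\varphi_f(Pg))(f)=0$. Every coefficient of $(Pg)(F)$ is thus killed by all the $\varphi_f$, and so vanishes.
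\end{proof}

\subsection{Isolated primes}
If Proposition \ref{upper} were false, we could vary one Fourier coefficient while fixing all earlier and all nearby ones.

\begin{lemma}\label{isolated}
Suppose that Proposition \ref{upper} fails. Let $K_0\subset K$ be a finitely generated field and let $W$ be a positive integer. Then for infinitely many primes $\ell$ there is a derivation $\partial$ of $K$, vanishing on $K_0$, with
\[
\partial A(\ell)=1,\qquad\partial A(n)=0\quad(n\leq\ell+W,\ n\neq\ell).
\]
\end{lemma}
\begin{proof}
Put $K_n=K_0(A(1),\ldots,A(n))$, and call $n$ \emph{new} if $A(n)$ is transcendental over $K_{n-1}$. By assumption, the number of new $n\leq T$ is not $O(T/\log^2T)$. By multiplicativity, every new $n$ is a prime power. There are $O(\sqrt T)$ proper prime powers up to $T$. By Brun's sieve \cite{HR}, there are $O_W(T/\log^2T)$ primes $\ell\leq T$ for which $(\ell,\ell+W]$ contains a prime. Hence there are infinitely many new primes $\ell>W$ for which $(\ell,\ell+W]$ contains no prime power.

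Each $n$ in such an interval is a product of two coprime integers, both at most $n/2<\ell$. So $A(n)\in K_{\ell-1}$. Differentiation with respect to $A(\ell)$ on $K_{\ell-1}(A(\ell))$ has the required properties, and it extends to $K$ because the characteristic is zero.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{upper}}
Suppose that the proposition fails. By Lemma \ref{generic}, there is a least $d|M$ such that $\mathrm{Sym}(V_{\leq d}\oplus V'_{\leq d})$ contains a nonzero bihomogeneous $P$ with $P(F)=0$. Choose a bidegree of least total degree in which this happens. Let $\mathcal{I}$ be the space of all $P$ of that bidegree in this subring with $P(F)=0$. It is finite dimensional, and it is $\Gamma$-stable by Lemmas \ref{steinberg} and \ref{generic}.

Fix a basis of $\mathcal{I}$. Let $K_0$ be generated by $\kappa$ and the coefficients of the basis elements, written in the variables $X_{d',r},Y_{d',r}$. For $P$ in the basis and $r\bmod d$, put
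\[
U_{P,r}=\frac{\partial P}{\partial X_{d,r}}(F),\qquad U'_{P,r}=\frac{\partial P}{\partial Y_{d,r}}(F).
\]
Choose $W$ so large that no nonzero series in this finite list is divisible by $q^{W/d}$.

Take $\ell\geq dW$ and $\partial$ as in Lemma \ref{isolated}, and let $r$ be the class of $\ell$ modulo $d$. Acting on coefficients, $\partial$ is a derivation of $K[[q^{1/M}]]$ that commutes with $\vartheta$. Modulo $q^{(\ell+W)/d}$ we have $\partial F_{d,r}\equiv q^{\ell/d}$, and $\partial F_{d,r'}\equiv0$ for $r'\neq r$. We also have $\partial F_{d',r'}\equiv0$ for $d'<d$, because $\ell/d'\geq(\ell+W)/d$. Apply $\partial$ to $P(F)=0$ and divide by $q^{\ell/d}$. This gives
\begin{equation}\label{window}
U_{P,r}+\Big(\frac{\ell}{d}-\frac{\kappa}{12}E_2\Big)U'_{P,r}\equiv0\pmod{q^{W/d}}.
\end{equation}
Some class $r$ contains two such primes $\ell$. Subtracting the two congruences \eqref{window} shows that $q^{W/d}$ divides $U'_{P,r}$, and then that it divides $U_{P,r}$. By the choice of $W$, both series vanish. The minimality of the degree now gives the polynomial identities
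\begin{equation}\label{missing}
\frac{\partial P}{\partial X_{d,r}}=\frac{\partial P}{\partial Y_{d,r}}=0\qquad\text{for all }P\in\mathcal{I}.
\end{equation}

Consider the space of $\xi\in V_{\leq d}^*$ such that the derivatives in the directions $(\xi,0)$ and $(0,\xi)$ kill $\mathcal{I}$. It is $\Gamma$-stable, and by \eqref{missing} it contains a nonzero element of $(V_{\leq d}/V_{<d})^*$. By Lemma \ref{steinberg} it contains all of $(V_{\leq d}/V_{<d})^*$. So $\mathcal{I}\subset\mathrm{Sym}(V_{<d}\oplus V'_{<d})$. For $d>1$ this contradicts the choice of $d$, and for $d=1$ it says that a nonzero constant vanishes at $F$. \qed

\section{Algebraic independence-II}\label{second}

\subsection{A lower bound for the transcendence degree}
We use the following theorem of Ax.

\begin{lemma}[{\cite[Theorem 3]{Ax}}]\label{ax}
Let $\delta$ be a derivation of a field of characteristic zero, with field of constants $C$. Suppose that $\delta v_j=\delta z_j/z_j$ for $1\leq j\leq n$, where $n\geq1$, and that the $v_j$ are linearly independent over $\Q$ modulo $C$. Then $\td_CC(v_1,\ldots,v_n,z_1,\ldots,z_n)\geq n+1$.
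\end{lemma}

\begin{proposition}\label{lower}
Let $\mathfrak{p}$ be a prime of $R$ with $3\notin\mathfrak{p}$ and $\dim R/\mathfrak{p}\geq3$. There is a constant $r_0$ such that, for every finite set $\Sigma$ of primes $\ell\equiv1\pmod3$, at least $|\Sigma|/2-r_0$ of the $A_\ell$ with $\ell\in\Sigma$ are algebraically independent over $\Q$ in $\Frac(R/\mathfrak{p})$.
\end{proposition}
\begin{proof}
By Krull's principal ideal theorem there is a prime $\mathfrak{q}\supset\mathfrak{p}+(y)$ such that $B=R/\mathfrak{q}$ has dimension $2$. An algebraic relation modulo $\mathfrak{p}$ can be written with coprime integer coefficients, and then it remains nontrivial over the prime field of $\Frac B$. So it suffices to prove independence in $B$, where $A_\ell=u_1^{e_\ell}+u_2^{e_\ell}$.

Suppose first that $3\in\mathfrak{q}$. Then $B=\F_3[[x_1,x_2]]$, and setting $x_2=0$ turns $A_\ell$ into $1+u_1^{e_\ell}$. Distinct monomials in the $u_1^{e_\ell}$ have the form $u_1^e$ with distinct $e\in\Z_3$. Any finite number of these are linearly independent, because they become distinct group elements in $\F_3[[x_1]]/(u_1^{3^n}-1)=\F_3[\Z/3^n\Z]$ for large $n$ (compare \cite{AMP}). So in this case all the $A_\ell$ are independent.

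Suppose now that $3\notin\mathfrak{q}$. By Cohen's structure theorem, $B$ is finite over a subring $\Z_3[[\tau]]$. Extend $d/d\tau$ to a derivation $\delta$ of $\Frac B$. Then $\delta B$ lies in a finitely generated $B$-module $\mathcal{M}$, and $\delta(\mathfrak{m}^n)\subset\mathfrak{m}^{n-1}\mathcal{M}$ for the maximal ideal $\mathfrak{m}$ of $B$. By Krull's intersection theorem, $\delta$ obeys the chain rule for power series in $x_1,x_2$. In particular
\[
\frac{\delta(u_i^e)}{u_i^e}=e\,\frac{\delta u_i}{u_i}\qquad(e\in\Z_3).
\]
Also $\delta u_1$ and $\delta u_2$ are not both zero, since $\delta\tau=1$. By symmetry we may assume that $\delta u_1\neq0$.

Adjoin indeterminates $t_1,t_2$ with $\delta t_i=\delta u_i/u_i$. Let $\mathcal{K}$ be the resulting field and $C$ its field of constants. Put $\mathcal{U}=\{u_1^au_2^b:a,b\in\Z_3\}$. The logarithmic derivative of $u_1^au_2^b$ is $\delta(at_1+bt_2)$, and $\td_CC(t_1,t_2)\leq2$. Lemma \ref{ax} therefore gives
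\begin{equation}\label{defect}
\mathrm{rank}\big(G/(G\cap C^\times)\big)-\td_CC(G)\leq1
\end{equation}
for every finitely generated subgroup $G\subset\mathcal{U}$. Choose $G_0$ for which the left side is maximal. Let $C_1$ be the algebraic closure of $C(G_0)$ in $\mathcal{K}$, and put $r_0=1+\td_CC_1$.

If $z_1,\ldots,z_n\in\mathcal{U}$ are multiplicatively independent modulo $C_1^\times$, they are algebraically independent over $C_1$. Indeed, adjoining them to $G_0$ raises the rank in \eqref{defect} by $n$, so by maximality it also raises the transcendence degree by $n$.

The group $\mathcal{K}^\times/C_1^\times$ is torsion free. Choose $z_1,\ldots,z_n\in\mathcal{U}$ that represent a basis of its subgroup generated by the $u_i^{e_\ell}$ ($\ell\in\Sigma$). Then
\[
u_1^{e_\ell}=c_\ell z^{\alpha_\ell},\qquad u_2^{e_\ell}=c'_\ell z^{\beta_\ell}\qquad(c_\ell,c'_\ell\in C_1^\times,\ \alpha_\ell,\beta_\ell\in\Z^n),
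\]
and $A_\ell$ is a Laurent polynomial in the independent variables $z_j$. It is nonzero, as $A_\ell\equiv2\pmod{\mathfrak{m}}$. For the lexicographic order on $\Z^n$ or for its opposite, the leading exponent of $A_\ell$ is $\alpha_\ell$ for all $\ell$ in a subset $\Sigma'$ with $|\Sigma'|\geq|\Sigma|/2$.

The elements $u_1^{e_\ell}$ ($\ell\in\Sigma'$) are multiplicatively independent modulo $C^\times$, because the $e_\ell$ are linearly independent and $\delta u_1\neq0$. By \eqref{defect}, the group they generate meets $C_1^\times$ in a group of rank at most $r_0$. So at least $|\Sigma'|-r_0$ of the vectors $\alpha_\ell$ ($\ell\in\Sigma'$) are linearly independent. Distinct monomials in the corresponding $A_\ell$ have distinct leading exponents, and hence these $A_\ell$ are algebraically independent.
\end{proof}

\subsection{Counting forms of a given weight}
\begin{proof}[Proof of Theorem \ref{indep}]
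It suffices to bound $|\mathcal{F}\cap H_k|$ for each family $\mathcal{F}$ of \S\ref{families}. Let $\mathfrak{p}=\mathfrak{P}\cap R$ and $B=R/\mathfrak{p}$. Then $B\subset K$, so $3\notin\mathfrak{p}$. There are $\gg T/\log T$ primes $\ell\leq T$ with $\ell\equiv1\pmod3$ when $T$ is large. Propositions \ref{upper} and \ref{lower} therefore force $\dim B\leq2$.

By strong multiplicity one, a form $f\in\mathcal{F}$ is determined by $\varphi_f:B\to\overline{\Q}_3$. If $\dim B=1$, then $B$ is finite over $\Z_3$ and $\mathcal{F}$ is finite. If the image $w$ of $u_1u_2$ in $B$ lies in $\Z_3$, then $\eta^{k-1}=w$ determines $k$, and again $\mathcal{F}$ is finite.

In the remaining case $B$ is finite over a subring $\Z_3[[\tau]]$. The minimal polynomial $\Psi$ of $w$ over this subring has no root in $\Z_3$. So for each $c\in\Z_3$, the power series $\Psi(c)\in\Z_3[[\tau]]$ is nonzero. By Weierstrass preparation, the number of its zeros in the open unit disc is at most the index of its first coefficient of maximal absolute value. This index is locally constant in $c$, since $\Psi(c)\equiv\Psi(c')$ modulo $c-c'$. It is therefore bounded on the compact set $\Z_3$.

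For $f\in\mathcal{F}\cap H_k$, the restriction of $\varphi_f$ to $\Z_3[[\tau]]$ is evaluation at a zero of $\Psi(\eta^{k-1})$ in the open unit disc. This leaves $O_{\mathcal{F}}(1)$ possibilities. Each has $O_{\mathcal{F}}(1)$ extensions to $B$, because $B$ is a finitely generated $\Z_3[[\tau]]$-module.
\end{proof}

\section{Simple zeros and proof of the corollaries}\label{application}

\subsection{Counting multiple zeros}
Several translates $f_L$ may have a multiple zero at the same point. Our auxiliary form accounts for all of them simultaneously when the corresponding $X_L$ are linearly independent. We therefore choose the basis \eqref{basis} separately at each point, in such a way that few multiple zeros are missed. The following standard fact makes this possible; for lattices with complex multiplication it describes the isogeny volcanoes of \cite{Ko}.

\begin{lemma}\label{height}
For each prime $p$ there is an integer-valued function $h_p$ on homothety classes of lattices $\Lambda\subset\C$ such that:
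\begin{enumerate}
\item $h_p(\Lambda')=h_p(\Lambda)$ if $\Lambda'\subset\Lambda$ has index prime to $p$;
\item at least $p-1$ sublattices $\Lambda'\subset\Lambda$ of index $p$ have $h_p(\Lambda')>h_p(\Lambda)$;
\item given $\Lambda'$, at most one lattice $\Lambda$ containing $\Lambda'$ with index $p$ has $h_p(\Lambda')>h_p(\Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix one representative $E$ in each homothety class of the rational planes $\Q\Lambda$. The $\Z_p$-lattices in $E\otimes\Q_p$, up to scalars, are the vertices of a $(p+1)$-regular tree. The sublattices of index $p$ of a given lattice represent its $p+1$ neighbors, and so do the superlattices of index $p$. The field $\{\alpha\in\C:\alpha E\subset E\}$ is either $\Q$ or imaginary quadratic. In the first case let $\mathcal{T}$ be any one vertex. In the second case let $\mathcal{T}$ consist of the lattices stable under the ring of integers. It is a vertex, an edge or a line, according as $p$ is inert, ramified or split.

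In both cases $\mathcal{T}$ is a subtree with all degrees at most $2$, and it is preserved by every $\alpha$ with $\alpha E=E$. Scale $\Lambda$ so that it lies in $E$, and let $h_p(\Lambda)$ be the distance from $\Lambda\otimes\Z_p$ to $\mathcal{T}$. This is well defined and satisfies (1). Every vertex has at least $p-1$ neighbors farther from $\mathcal{T}$, and at most one neighbor closer to it. This gives (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{multiple}]
Form $\mathcal{S}$ over $\C$ with $a_p=a_f(p)$. Each $X_L$ belongs to some basis \eqref{basis}, so it is nonzero. By Lemma \ref{hyper}, the ideal $\bigcap_{L\in\mathcal{B}}(X_L,Y_L)$ contains a nonzero $P$ of degree
\[
D\leq5\sqrt{2NQ}\leq8\sqrt{NQ}.
\]
The ideal is bigraded, so we may take $P$ bihomogeneous. By hypothesis $\Phi=P(f)$ is nonzero. It is a holomorphic modular form for $\Gamma(M)$ of weight at most $D(k+2)$.

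Put $\Lambda_z=\Z z+\Z$, and define functions on homothety classes of lattices by
\[
\mu(\Lambda_z)=\max\{\ord_zf-1,0\},\qquad\nu(\Lambda_z)=\nu_z=\tfrac12|\mathrm{Aut}\,\Lambda_z|.
\]
For $L=\Z^2\gamma$, the lattice $L(z)=\{az+b:(a,b)\in L\}$ is homothetic to $\Lambda_{\gamma z}$. So $f_L$ and $\vartheta f_L$ both vanish at $z$ to order at least $\mu(L(z))$.

Write $P$ in the coordinates $X_L,Y_L$ given by any basis \eqref{basis}. For each $L$ in this basis, every monomial of $P$ is divisible by $X_L$ or $Y_L$. Hence
\begin{equation}\label{order}
\ord_z\Phi\geq\sum_{L:\ L_p\neq L_p^0\text{ for all }p}\mu(L(z)).
\end{equation}
For fixed $z$, choose each $L_p^0$ uniformly at random among the sublattices of index $p$ with $h_p(L_p^0(z))>h_p(\Lambda_z)$. By Lemma \ref{height}(1) and (2), a given $L$ occurs in \eqref{order} with probability at least $w(\Lambda_z,L(z))$, where
\[
w(\Lambda,\Lambda')=1-\sum_{\substack{p|M\\h_p(\Lambda')>h_p(\Lambda)}}\frac{1}{p-1}.
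\]
Since $\mu\geq0$, taking expectations gives
\[
\ord_z\Phi\geq\sum_{\Lambda'\subset\Lambda_z}w(\Lambda_z,\Lambda')\mu(\Lambda').
\]
Here and below, inclusions of lattices have index dividing $M$.

Let $I=[\Gamma:\pm\Gamma(M)]$. The group $\Gamma(M)$ has no elliptic points, and each $z\in\mathbb{X}$ has $I/\nu_z$ preimages in $\Gamma(M)\backslash\mathbb{H}$. The form $\Phi$ has at most $ID(k+2)/12$ zeros there, counted with multiplicity. Summing over homothety classes, we obtain
\begin{equation}\label{transport}
\frac{D(k+2)}{12}\geq\sum_{[\Lambda]}\frac{1}{\nu(\Lambda)}\sum_{\Lambda'\subset\Lambda}w(\Lambda,\Lambda')\mu(\Lambda')
=\sum_{[\Lambda']}\frac{\mu(\Lambda')}{\nu(\Lambda')}\sum_{\Lambda\supset\Lambda'}w(\Lambda,\Lambda').
\end{equation}
The equality holds because both sides are finite sums that count each homothety class of pairs $\Lambda'\subset\Lambda$ with weight $2/|\mathrm{Aut}\,\Lambda\cap\mathrm{Aut}\,\Lambda'|$.

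For fixed $\Lambda'$ there are $Q$ lattices $\Lambda\supset\Lambda'$, given by $p+2$ independent choices at each $p|M$. By Lemma \ref{height}(1) and (3), at most $Q/(p+2)$ of them have $h_p(\Lambda')>h_p(\Lambda)$. As every $p|M$ is at least $5$,
\[
\sum_{\Lambda\supset\Lambda'}w(\Lambda,\Lambda')\geq Q\Big(1-\sum_{p\geq5}\frac{1}{(p-1)(p+2)}\Big)\geq\frac Q2.
\]
At a multiple zero we have $\ord_zf\leq2\mu(\Lambda_z)$. So \eqref{transport} and $k\geq12$ give
\[
\sum_{\substack{z\in\mathbb{X}\\\ord_zf\geq2}}\frac{\ord_zf}{\nu_z}\leq\frac{4D}{Q}\cdot\frac{k+2}{12}\leq4k\sqrt{\frac NQ}.
\]
The theorem follows from \eqref{valence}.
\end{proof}

\subsection{Application to the number of simple zeros}
Given $\epsilon>0$, choose a squarefree $M>1$ prime to $6$ with $4\sqrt{N/Q}<\epsilon/24$, and let $D=8\sqrt{NQ}$. By Theorem \ref{multiple}, a form of weight $k>24/\epsilon$ that fails \eqref{goal} has a relation of level $M$ and degree at most $D$.

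\begin{proof}[Proof of Theorem \ref{main}]
For $k>24/\epsilon$, apply Theorem \ref{indep} with these $M$ and $D$. For $k\leq24/\epsilon$ we have $|H_k|=O_\epsilon(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{degree}]
Write $f=\Delta^mE_4^aE_6^bP_f(j)$, where $k=12m+4a+6b$ with $0\leq a\leq2$ and $0\leq b\leq1$, and $P_f$ is a polynomial over $\Q(f)$. Conjugating $f$ conjugates $P_f$. This preserves the multiplicities of the roots and fixes $0$ and $1728$, so it preserves $S(f)$. A form that fails \eqref{goal} thus yields $[\Q(f):\Q]$ such forms in $H_k$, and Theorem \ref{main} bounds this number.
\end{proof}

\begin{proof}[Proof of Corollary \ref{size}]
A form of large weight that fails \eqref{goal} lies in one of the finitely many families of \S\ref{families}. Take $T$ so large that the transcendence degree in Proposition \ref{upper} is less than $\epsilon\pi(T)$ for every family. For each family $\mathcal{F}$ and each set $\Sigma$ of at least $\epsilon\pi(T)$ primes up to $T$, we can then fix a nonzero integer polynomial that vanishes at $(a_f(p))_{p\in\Sigma}$ for all $f\in\mathcal{F}$. This is a finite list of polynomials.

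Suppose that $f\in\mathcal{F}$ and $|\lambda_f(p)|\geq e^{-ck}$ for $p\in\Sigma$. Together with Deligne's bound $|\lambda_f(p)|\leq2$, this shows that each monomial of the corresponding polynomial satisfies
\[
\Big|\prod_{p\in\Sigma}a_f(p)^{m_p}\Big|=\Big(\prod_{p\in\Sigma}p^{m_p}\Big)^{\frac{k-1}{2}}e^{O_{\epsilon,T}(ck+1)}.
\]
Distinct monomials give distinct integers $\prod p^{m_p}$. If $c$ is small and $k$ is large, one term exceeds the sum of all the others in absolute value, so the polynomial cannot vanish. This is a contradiction.
\end{proof}

\end{document}
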